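\documentclass{amsart}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\R}{\mathbf R}
\newcommand{\eps}{\varepsilon}
\newcommand{\lin}{\mathcal L}
\newcommand{\acal}{\mathcal A}
\newcommand{\pcal}{\mathcal P}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\big\langle #1\big\rangle}

\begin{document}

\title[Effective estimates for self-similar surfaces]{Effective Estimates for Complete Embedded Self-Similar Surfaces under Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a properly embedded self-shrinker of genus $g$ in $\R^3$ has curvature and inverse normal injectivity radius at most $e^{C(g+1)}(1+|x|)^2$, and entropy $O(g/\log g)$. The constants are absolute, and nothing is assumed about the area or the ends. Known examples show that the exponential dependence on $g$ is the correct one. The same method applies to closed embedded minimal surfaces in the round three-sphere. There it makes the Choi--Schoen compactness theorem effective, with the optimal rate, and shows that the linear area bound of Choi and Wang can be replaced by a sublinear one.
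\end{abstract}

\maketitle

\section{Introduction}

This article is about a priori estimates for properly embedded surfaces $\Sigma\subset\R^3$ that satisfy the self-shrinker equation
\begin{equation}\label{eq:shrinker}
H+\tfrac12\,x\cdot\nu=0,
\end{equation}
where $\nu$ is a unit normal and $H\nu$ is the mean curvature vector.

These surfaces describe the singularities of mean curvature flow \cite{huisken}. By the work of Ilmanen \cite{ilmanen} and of Bamler and Kleiner \cite{BK}, every blow-up at the first singular time of a closed embedded surface of genus $g$ is an embedded self-shrinker of multiplicity one and genus at most $g$. Brendle \cite{brendle0} classified those of genus zero. Examples of large genus were built by Nguyen \cite{nguyen} and by Kapouleas, Kleene and M{\o}ller \cite{KKM}. Many more have followed \cite{BNS,IW,ketover,HMW,SZ}, and even in genus one Angenent's torus is not the only closed example \cite{palasek}. A list of all singularities now seems out of reach, so it is natural to ask how complicated a self-shrinker of genus $g$ can be.

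The examples behave in very different ways. The handles in \cite{nguyen} have size comparable to $1/g$, while the catenoidal bridges in \cite{SZ} are exponentially small in $g$. In the other direction, the known curvature bounds come from arguments by contradiction and give no rate. This is so for the compactness theorem of Choi and Schoen \cite{CS} on minimal surfaces, for its analogue for self-shrinkers of bounded genus and area growth \cite{CMcompact,SW}, and for Song's theorem \cite{song} that the curvature of a self-shrinker of finite genus grows at most linearly. The best known area bounds are linear in the genus. They combine an eigenvalue estimate with a conformal test function argument; see \cite{CW,YY} for minimal surfaces and \cite{CZ,CMentropy} for closed self-shrinkers.

To state our results, we set
\begin{equation}\label{eq:k}
k(x)=\sup_{y\in\Sigma\setminus\{x\}}\frac{2\,|(y-x)\cdot\nu(x)|}{|y-x|^2},\qquad
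\lambda=\frac1{4\pi}\int_\Sigma e^{-|x|^2/4}.
\end{equation}
The two open balls of radius $1/k(x)$ tangent to $\Sigma$ at $x$ miss $\Sigma$. Thus $k$ bounds the principal curvatures and also keeps different sheets apart. The number $\lambda$ is the entropy of $\Sigma$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every properly embedded self-shrinker $\Sigma\subset\R^3$ of finite genus $g$ has the following properties:
\begin{enumerate}
\item For all $x\in\Sigma$,
\[
k(x)\le(1+|x|)\exp\Big(C(g+1)+C\sqrt{(g+1)\log(2+|x|)}\Big).
\]
\item For all $x\in \Sigma$, we have $|A|(x)\le\sqrt2\,k(x)\le e^{C(g+1)}(1+|x|)^2$.
\item $\lambda\le C(g+2)/\log(g+2)$.
\end{enumerate}
\end{theorem}

By the results of \cite{ilmanen,BK} recalled above, (3) bounds the Gaussian density of every singularity at the first singular time of a closed embedded surface of genus $g$. The bound involves nothing about the initial surface except its genus.

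\begin{theorem}\label{thm:sphere}
There is an absolute constant $C$ such that every closed embedded minimal surface $\Sigma$ of genus $g$ in the unit sphere $S^3\subset\R^4$ satisfies
\[
\sup_\Sigma|A|\le\sqrt2\,\sup_\Sigma k\le e^{C(g+1)},\qquad \area(\Sigma)\le \frac{C(g+2)}{\log(g+2)}.
\]
\end{theorem}

The exponential rate cannot be improved in either theorem. The doubled planes of Shao and Zou \cite{SZ}, and Kapouleas's doublings of the equator along two parallel circles \cite{kapouleas}, have genus comparable to a parameter $m$ and contain, in a fixed ball, bridges whose waists are exponentially small in $m$. We make no such claim for the area bounds. Lawson's surfaces $\xi_{m,m}$ \cite{lawson} have area of order $\sqrt g$, and we do not know the true rate. We also do not know whether the square root in (1) can be dropped. Finally, our estimates do not decide Ilmanen's conjecture on cylindrical ends \cite{ilmanen-lectures}, which motivated \cite{nguyen}.

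Here is an outline of the proof. We work with a function $u$ that is essentially $\log k$, and call a region \emph{thin} when $u$ is large on it. A two-point maximum principle shows that $u$ satisfies an inequality of the form $\Delta u\ge c|\nabla u|^2-C|A|^2$. By the Gauss--Bonnet formula, the Dirichlet energy of $u$ is then at most of order $G=g+\lambda$. Where $k$ is much larger than $|A|$, the term $-C|A|^2$ can be replaced by a positive constant, which expresses the instability of self-shrinkers. The rest of the set $\{u>b\}$ consists of necks of size about $e^{-b}$ or less, and these can be cut out at a cost of $G/b$. Hence $\{u>b\}$ has Gaussian area $O(G/b)$. Since there is little room in $\R^3$ for the complementary set, the entropy bound follows. Next, for $b$ a large multiple of $G$, the set $\{u>b\}$ is small. A point where $u=M\gg b$ is surrounded by a disk of radius about $e^{-M}$ on which $u\approx M$. Such a disk has capacity at least $c/M$, so it forces the energy of $u$ to be at least $cM$. Therefore $M\le CG$. Huisken's monotonicity formula carries this argument from the origin to distant points.

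\subsection{What is new in the argument}

The usual proof of compactness turns two nearby sheets into a positive Jacobi field on a limit surface. This requires a fixed genus and loses all constants. We never pass to a limit of surfaces of genus $g$, and we never split $\Sigma$ into sheets and necks. Two observations make this possible. First, a weighted second derivative test reverses the sign of the term $|A|^2$ in the known inequality for $k$, wherever $k\gg|A|$ (Proposition \ref{prop:twopoint}). Second, Simons' identity provides a single cut-off function that removes all the necks at once, with an energy linear in the genus (Lemma \ref{lem:cutoff}).

\subsection{What is borrowed from earlier work}

The use of $k$ in a maximum principle is due to Andrews \cite{andrews}; see also \cite{ALM,brendle-lawson}. Its semiconvexity and the favorable gradient term in its differential inequality were exploited by Brendle \cite{brendle-inscribed}. The closest precedent for Section \ref{sec:thin} is the proof of the multiplicity one conjecture by Bamler and Kleiner \cite{BK}. They integrate the logarithm of a separation function against the backward heat kernel and show that very small necks have little effect. Their argument is qualitative in the genus. The last step is a level set iteration in the manner of De Giorgi.

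\subsection*{Remark}
In our normalization the self-shrinking sphere has radius $2$. Dividing by $\sqrt2$ gives the normalization of \cite{nguyen}.

\subsection{Notation and standard facts}
\begin{itemize}
\item $C$ and $c$ are positive absolute constants, and $a\lesssim b$ means $a\le Cb$. Integrals are over $\Sigma$ unless stated otherwise.
\item $\gamma=(4\pi)^{-1}e^{-|x|^2/4}$, $\ \omega=(16+|x|^2)^{1/2}$, $\ \lin=\Delta-\frac12x\cdot\nabla$, and $G=g+\lambda\ge1$.
\item The principal curvatures $\kappa_i$ satisfy $\partial_i\nu=-\kappa_ie_i$. From \eqref{eq:shrinker} and Simons' identity (see \cite{CMgeneric}),
\begin{equation}\label{eq:identities}
\nabla H=\tfrac12Ax^T,\quad \lin|x|^2=4-|x|^2,\quad \lin|A|^2=2|\nabla A|^2+|A|^2-2|A|^4.
\end{equation}
In particular, $\ell:=\log\omega$ satisfies $\lin\ell\le\frac18$, $|\nabla\ell|\le\min(\frac18,\frac1\omega)$ and $|\nabla^2\ell|\lesssim1+|A|$.
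\item A proper self-shrinker has $\lambda<\infty$ \cite{DX}, and $\lambda$ bounds its Gaussian area at every center and scale \cite[Lemma 7.10]{CMgeneric}. Hence
\begin{equation}\label{eq:area}
\area(\Sigma\cap B_R(p))\lesssim\lambda R^2\quad\text{for all $p$ and $R$.}
\end{equation}
\item By \eqref{eq:area} and Ilmanen's local Gauss--Bonnet estimate \cite[Theorem 3]{ilmanen},
\begin{equation}\label{eq:GB}
\int_{B_R(p)}|A|^2\lesssim G+\int_{B_{2R}(p)}H^2 .
\end{equation}
As $|H|\le|x|/2$, this gives $\int_{B_R(0)}|A|^2\lesssim G(1+R)^4$.
\item For compactly supported Lipschitz $f$, the Michael--Simon inequality \cite{MS} reads
\begin{equation}\label{eq:MS}
\|f\|_{L^2}\lesssim\int|\nabla f|+|H||f|.
\end{equation}
\end{itemize}

\section{Construction of the separation function}\label{sec:construction}

Let $\Lambda\ge4$ be a large absolute constant. It is fixed in the proof of Proposition \ref{prop:twopoint}(1), which does not use Lemma \ref{lem:balls}.

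\begin{definition}
We set
\[
K=\max(k,\Lambda|A|,\Lambda\omega),\quad r=\frac1K,\quad u=\log\frac K{\Lambda\omega},\quad Y=\frac12\log\Big(1+\frac{|A|^2}{\omega^2}\Big),
\]
and we define
\[
\acal=I+2rA,\qquad \pcal f=\dv(\acal\nabla f)-\tfrac12x\cdot\nabla f .
\]
\end{definition}

Both $u$ and $Y$ are nonnegative, $Y$ is smooth, and the eigenvalues of $\acal$ lie in $[\frac12,\frac32]$.

The quotient in \eqref{eq:k} approaches the absolute value of a normal curvature as $y\to x$, and tends to $0$ as $|y|\to\infty$. So $k$ is continuous. If $k(x)=K(x)$, then $k(x)>\max|\kappa_i|$. For points near $x$, the supremum in \eqref{eq:k} is therefore attained in a compact set of $y$'s not containing $x$. Near such a point $k$ is a supremum of functions that are uniformly bounded in $C^2$. It follows that $K$ and $u$ are locally Lipschitz and locally semiconvex.

Consequently $u$ is twice differentiable almost everywhere, and the singular part of its distributional Hessian is nonnegative. The same is true of $U=(u-b)_+$ for $b\ge0$. We understand $\pcal u$ in the pointwise sense. Since $\acal$ is positive and locally Lipschitz,
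\begin{equation}\label{eq:weak}
-\int\Big(\acal\nabla U\cdot\nabla\zeta+\tfrac12\zeta\,x\cdot\nabla U\Big)\ge\int_{\{u>b\}}\zeta\,\pcal u
\end{equation}
for all compactly supported Lipschitz functions $\zeta\ge0$.

The next lemma says that $r(x)$ is a regularity scale for $\Sigma$. Its constants depend on neither the area nor the genus.

\begin{lemma}\label{lem:balls}
There is $c_0\in(0,\frac12)$ such that the following holds for every $x\in\Sigma$, with $r=r(x)$:
\begin{enumerate}
\item $|\nabla A|\lesssim r^{-2}$ and $|\nabla^2A|\lesssim r^{-3}$ at $x$.
\item The set $\Sigma\cap B_{c_0r}(x)$ has area at least $cr^2$, and $cK(x)\le K\le CK(x)$ on it.
\end{enumerate}
\end{lemma}

\begin{proof}
Move $x$ to the origin, make the tangent plane horizontal, and dilate by $1/r$. The new surface lies in $\{|y_3|\le|y|^2/2\}$, and it has $|H|\le1$ in $B_1$ because $K\ge\Lambda\omega$. Let $\delta\in(0,1)$ be small enough for Allard's regularity theorem \cite{allard}. We claim that the area ratio of the new surface in $B_\rho$ is at most $1+\delta$ for all $\rho\le c$.

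If not, there is a sequence of such surfaces whose area ratios equal $1+\delta$ at radii $\rho_j\to0$. Dilate them by $1/\rho_j$. On compact sets their mean curvatures tend to zero and they collapse into a plane. We use White's constancy theorem \cite[Theorems 2.6 and 4.1]{white}: for surfaces with locally bounded mean curvature, if the set of points where area blows up lies in a connected properly embedded surface, then it is empty or it is that whole surface. Here the set misses $B_1$, so it is empty. A subsequence therefore converges to a stationary integral varifold supported in the plane. This limit has constant integer multiplicity, which must equal $1+\delta$. The contradiction proves the claim.

By Allard's theorem and Schauder estimates, $\Sigma\cap B_{cr}(x)$ is a single graph with scale invariant $C^4$ bounds. This gives (1) and the area bound. At a point $x'\in\Sigma\cap B_{cr/2}(x)$, the quotient in \eqref{eq:k} is $O(1/r)$, both for $y$ on the graph and for $|y-x'|\ge cr/2$. Hence $K(x')\lesssim K(x)$. Take $c_0\le c/2$. If $x'\in B_{c_0r}(x)$ and $K(x')\le K(x)$, then $x\in B_{c_0r(x')}(x')$, and we may exchange the two points to get $K(x)\lesssim K(x')$.
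\end{proof}

\section{Estimates on the separation function}\label{sec:estimates}

\begin{proposition}\label{prop:twopoint}
If $\Lambda$ is large enough, the following inequalities hold almost everywhere:
\begin{enumerate}
\item $\pcal u\ge\frac14+\frac14|\nabla u|^2-e^{4Y-4u}|\nabla Y|^2$ on $\{K=k\}$.
\item $\pcal u\ge\frac14|\nabla u|^2-C|A|^2$ on $\{u>0\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
In the proof of (1), the constants do not depend on $\Lambda$. Let $x$ be a point where $K=k$ and $r$ is twice differentiable, and let $y$ attain the supremum in \eqref{eq:k}. Put $d=y-x$, and choose the sign of $\nu$ so that $h:=d\cdot\nu(x)>0$. Then $|d|^2=2rh$ and $h\le2r$. The function
\[
Z(x',y')=\tfrac12|y'-x'|^2-r(x')\,(y'-x')\cdot\nu(x')
\]
is nonnegative and vanishes at $(x,y)$. Let $e_1,e_2$ be principal directions at $x$, and write
\[
d_i=d\cdot e_i,\qquad x_i=x\cdot e_i,\qquad t_i=r\kappa_i .
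\]
We have $r|A|\le1/\Lambda$ and $r\omega\le1/\Lambda$.

The vanishing of the derivatives in $x'$ gives
\begin{equation}\label{eq:first}
(1-t_i)\,d_i=-h\,\nabla_ir .
\end{equation}
The vanishing of the derivatives in $y'$ shows that $\nu-d/r$ is a unit normal at $y$. This vector is the reflection of $\nu$ across $d^\perp$, so the vectors $f_i=e_i-2d_id/|d|^2$ form an orthonormal basis of $T_y\Sigma$. In the corresponding normal coordinates, the Codazzi equations and \eqref{eq:first} give
\begin{align}
Z_{x_ix_i}&=(1-t_i)(1-h\kappa_i)-h\nabla_i\nabla_ir+2\kappa_id_i\nabla_ir+r\nabla_{d^T}A_{ii},\label{eq:Zxx}\\
Z_{x_iy_i}&=-(1-t_i)\,f_i\cdot e_i-(f_i\cdot\nu)\nabla_ir=-(1-t_i).\notag
\end{align}
Using \eqref{eq:shrinker} at both points, we also find
\begin{equation}\label{eq:Zyy}
\sum_iZ_{y_iy_i}=2+\tfrac12\,y\cdot(r\nu-d)=2-rH+hH-\tfrac12rh-\tfrac12\sum_ix_id_i .
\end{equation}

We apply the second derivative test in the directions $(\sqrt{1+2t_i}\,e_i,f_i)$:
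\[
\sum_i\Big[(1+2t_i)Z_{x_ix_i}+2\sqrt{1+2t_i}\,Z_{x_iy_i}+Z_{y_iy_i}\Big]\ge0 .
\]
The terms are collected with the help of the following formulas, the last of which uses \eqref{eq:identities} and \eqref{eq:first}:
\begin{gather*}
\sum_i\Big[(1+2t_i)(1-t_i)-2\sqrt{1+2t_i}\,(1-t_i)+1\Big]=rH+r^2|A|^2+O(r^3|A|^3),\\
\sum_i(1+2t_i)(1-t_i)h\kappa_i=hH+hr|A|^2+O(r^3|A|^3),\\
\sum_i(1+2t_i)\,r\nabla_{d^T}A_{ii}-\tfrac12\sum_ix_id_i=\tfrac12h\,x\cdot\nabla r+r^2\nabla_{d^T}|A|^2 .
\end{gather*}
All terms containing $H$ cancel. By \eqref{eq:first}, $|d^T|\le2h|\nabla r|$. Dividing by $h$, we obtain
\begin{equation}\label{eq:r}
\acal^{ij}\nabla_i\nabla_jr-\tfrac12x\cdot\nabla r+\tfrac12r\le r|A|^2\Big(\frac rh-1\Big)+\frac{Cr^3|A|^3}h+C|A||\nabla r|^2+Cr^2\big|\nabla|A|^2\big||\nabla r|.
\end{equation}
Since $2rh-h^2=|d^T|^2\le4h^2|\nabla r|^2$, we have $r/h\le\frac12+2|\nabla r|^2$. For large $\Lambda$, the first three terms on the right of \eqref{eq:r} thus add up to at most $-\frac14r|A|^2+C|A||\nabla r|^2$. In terms of $w=-\log r$, this becomes
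\[
\acal^{ij}\nabla_i\nabla_jw-\tfrac12x\cdot\nabla w\ge\tfrac12+\tfrac14|A|^2+\Big(1-\frac C\Lambda\Big)|\nabla w|^2-Cr^2\big|\nabla|A|^2\big||\nabla w|.
\]

It remains to pass to divergence form and to $u=w-\ell-\log\Lambda$. By the Codazzi equations, $\dv\acal=-2rA\nabla w+rAx^T$, so that $|\dv\acal|\le(2|\nabla w|+|A|)/\Lambda$. Consequently
\[
\pcal\ell\le\tfrac18+\frac C\Lambda\big(1+|A|+|\nabla w|\big).
\]
Differentiating $|A|^2=\omega^2(e^{2Y}-1)$ gives
\begin{equation}\label{eq:gradA}
r^2\nabla|A|^2=2\Lambda^{-2}e^{2Y-2u}\nabla Y+2r^2|A|^2\nabla\ell .
\end{equation}
By Young's inequality we conclude that, for $\Lambda$ large,
\[
\pcal u\ge\tfrac13+\tfrac12|\nabla w|^2-e^{4Y-4u}|\nabla Y|^2 .
\]
As $|\nabla u|^2\le2|\nabla w|^2+\frac1{32}$, this proves (1). From now on $\Lambda$ is fixed.

We turn to (2). On $\{K=k\}$, Lemma \ref{lem:balls} and \eqref{eq:gradA} show that $e^{2Y-2u}|\nabla Y|\lesssim|A|$, so (2) follows from (1). On the rest of $\{u>0\}$ we have $K=\Lambda|A|$. At almost every point of this set, $K$ agrees to second order with the smooth function $\Lambda|A|$. Lemma \ref{lem:balls} gives $|\nabla u|+|\dv\acal|\lesssim K$ and $|\nabla^2u|\lesssim K^2$ there, and we also have $|x|\le K$. Hence $|\pcal u|+|\nabla u|^2\lesssim K^2\lesssim|A|^2$.
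\end{proof}

\begin{corollary}\label{cor:energy}
For $x_0\in\R^3$ and $\sigma=(1+|x_0|^2)^{-1}$, we have
\[
\int|\nabla u|^2\gamma\lesssim G\qquad\text{and}\qquad\int_{B_{\sqrt\sigma}(x_0)}|\nabla u|^2\lesssim G .
\]
\end{corollary}

\begin{proof}
Let $\eta$ be a cut-off function. Take $b=0$ in \eqref{eq:weak}, and $\zeta=\eta^2\mu$ with $\mu=\gamma$ or $\mu=1$. Proposition \ref{prop:twopoint}(2) and Young's inequality give
\[
\int\eta^2|\nabla u|^2\mu\lesssim\int\big(|\nabla\eta|^2+\eta^2|x|^2+\eta^2|A|^2\big)\mu .
\]
For $\mu=\gamma$, let $\eta$ increase to $1$. For $\mu=1$, take $\eta$ supported in $B_{2\sqrt\sigma}(x_0)$, and note that $|x|^2\lesssim1/\sigma$ on $B_{4\sqrt\sigma}(x_0)$. In both cases \eqref{eq:area} and \eqref{eq:GB} bound the right side by $CG$.
\end{proof}

\begin{lemma}\label{lem:Y}
We have $\lin Y\ge e^{-2Y}|\nabla Y|^2-C|A|^2$.
\end{lemma}

\begin{proof}
A point where $A=0$ is a minimum of $Y$, and the inequality is clear there. So assume $A\neq0$. Split the symmetric tensor $\nabla A$ orthogonally into its trace-free part $S$ and a remainder of norm at most $C|\nabla H|$. In dimension two and in a principal frame, $|S|^2=4(S_{111}^2+S_{211}^2)$ and $\sum_{j,l}A_{jl}S_{ijl}=(\kappa_1-\kappa_2)S_{i11}$. It follows that $|\nabla|A||\le|\nabla A|/\sqrt2+C|\nabla H|$. Since $|\nabla H|\le\omega|A|$, we get
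\[
|\nabla A|^2\ge2|\nabla|A||^2-C\omega|A||\nabla|A||.
\]
Let $\beta=|A|^2/\omega^2$ and $v=\frac12\log\beta$. By \eqref{eq:identities},
\[
\lin v=\frac{|\nabla A|^2-2|\nabla|A||^2}{|A|^2}+\frac12-|A|^2-\lin\ell\ge-C-|A|^2-C\omega|\nabla v| .
\]
As $Y=\frac12\log(1+e^{2v})$, we obtain
\[
\lin Y\ge\frac{2\beta|\nabla v|^2}{(1+\beta)^2}-\frac\beta{1+\beta}\big(C+|A|^2+C\omega|\nabla v|\big)\ge\frac{\beta|\nabla v|^2}{(1+\beta)^2}-C|A|^2 .
\]
The first term on the right equals $|\nabla Y|^2/\beta$, and $\beta\le e^{2Y}$.
\end{proof}

\section{Construction of the weights}\label{sec:weights}

Fix $x_0\in\R^3$. We need a family of Gaussians that starts at $x_0$, at the scale of Corollary \ref{cor:energy}, and ends near the origin at unit scale.

\begin{definition}
Let $\sigma=(1+|x_0|^2)^{-1}$ and $N=1+\log(1/\sigma)$. For $0\le\theta\le N$, we set
\[
s=1-(1-\sigma)e^{-\theta},\quad x_\theta=e^{-\theta/2}x_0,\quad \xi=\frac{|x-x_\theta|}{\sqrt s},\quad \Phi=\Phi_\theta=\frac{e^{-\xi^2/4}}{4\pi s},
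\]
and we write $\av f=\int_0^N\!\int_\Sigma f\,\Phi_\theta\,d\theta$.
\end{definition}

If $x_0=0$, then $N=1$ and $\Phi_\theta=\gamma$. If $x_0\ne0$, then $s$ stays below $1$, so $\Phi_\theta$ is bounded by a multiple of $\gamma$, with a factor depending on $x_0$. This remark is used only to see that integrals converge. A direct computation with \eqref{eq:shrinker} gives Huisken's monotonicity formula in the form
\begin{equation}\label{eq:huisken}
\partial_\theta\Phi=\Delta\Phi+\tfrac12\dv(\Phi x^T)+\tfrac14\big|s^{-1}(x-x_\theta)^\perp-x^\perp\big|^2\Phi .
\end{equation}

\begin{lemma}\label{lem:weights}
The weights have the following properties:
\begin{enumerate}
\item $|\nabla\log\Phi|^2\le\xi^2/s$ and $1/s\lesssim\omega^2(1+\xi)^2$.
\item $\av{(1+\xi)^4(|A|^2+1/s)}\lesssim GN$.
\item $\int|A|^2\Phi_N\lesssim G$ and $\int\Phi_N^2/\gamma\lesssim\lambda$.
\end{enumerate}
\end{lemma}

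\begin{proof}
The first inequality in (1) is immediate. For the second, $s\ge\frac12$ if $\theta\ge1$, while for $\theta\le1$ we have $1/s\le1+|x_0|^2\lesssim1+|x_\theta|^2\lesssim1+|x|^2+\xi^2$.

In (2), the term with $1/s$ is bounded using \eqref{eq:area} and $\int_0^Nd\theta/s\lesssim N$. For the other term, let $t=-e^\theta$ and consider the mean curvature flow $M_t=\sqrt{-t}\,\Sigma$. Let $\rho$ be the backward heat kernel centered at $(x_0,t_0)$, where $t_0=\sigma-1$. Changing variables,
\[
\av{(1+\xi)^4|A|^2}=\int_{-e^N}^{-1}\int_{M_t}(1+\xi)^4|A|^2\rho\,dt,\qquad\xi=\frac{|x-x_0|}{\sqrt{t_0-t}} .
\]
The time interval is a union of at most $CN$ intervals $I$, on each of which $R^2\le t_0-t\le2R^2$ for some $R$. For a cut-off function $\eta$, the flow satisfies
\[
\frac d{dt}\int_{M_t}\eta^2\le-\frac12\int_{M_t}\eta^2H^2+2\int_{M_t}|D\eta|^2 .
\]
Together with \eqref{eq:area}, this gives $\int_I\int_{M_t\cap B_{2jR}(x_0)}H^2\lesssim\lambda j^2R^2$ for all $j\ge1$. By \eqref{eq:GB}, we get $\int_I\int_{M_t\cap B_{jR}(x_0)}|A|^2\lesssim Gj^2R^2$. Summing over $j$ against the Gaussian factor, we see that each interval $I$ contributes at most $CG$.

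For (3), note that $|x_N|\le1$ and $\frac12\le s\le1$ at $\theta=N$. Both $\Phi_N$ and $\Phi_N^2/\gamma$ are then bounded by $Ce^{-|x|^2/8}$, and we apply \eqref{eq:GB} and \eqref{eq:area}.
\end{proof}

Given $b\ge1$, let $\varphi$ be the function of $Y$ that equals $1$ for $Y\le b/4$, vanishes for $Y\ge b/2$, and is linear in between. This cut-off function removes the necks.

\begin{lemma}\label{lem:cutoff}
We have $\av{e^{-2Y}|\nabla Y|^2}\lesssim GN$ and $\av{|\nabla\varphi|^2}\lesssim GN/b$.
\end{lemma}

\begin{proof}
Suppose that $V$ is locally $C^{1,1}$, that $0\le V\le|A|^2$, and that $\lin V\ge f-C|A|^2$ with $f\ge0$. Multiply by $\Phi$ and by a cut-off function of $|x|/R$, and integrate by parts twice. The terms with derivatives of the cut-off function vanish as $R\to\infty$, because $\int_{B_R}|A|^2$ grows polynomially. By \eqref{eq:huisken} and Lemma \ref{lem:weights},
\[
\av f\le\int V\Phi_N+C\av{|A|^2}\lesssim GN .
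\]
The first estimate is the case $V=Y$, by Lemma \ref{lem:Y}. For the second, take $V=\psi(Y)$, where $\psi(0)=\psi'(0)=0$ and $\psi''$ is $4/b$ times the indicator function of $[b/4,b/2]$. Then $0\le\psi'\le1$, so $\lin V\ge\frac b4|\nabla\varphi|^2-C|A|^2$.
\end{proof}

\section{The thin part of the surface}\label{sec:thin}

\begin{proposition}\label{prop:thin}
Let $b\ge1$ and $U=(u-b)_+$.
\begin{enumerate}
\item We have $\int_{\{u>b\}}\gamma\lesssim G/b$.
\item If $\int U^2\gamma<\infty$, then $\int U\Phi_0\le\int U\Phi_N+CGN/b$ for every $x_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X=\nabla\log\Phi+\frac12x^T$ and $J=-\av{\nabla U\cdot X}$. By Corollary \ref{cor:energy} and Lemma \ref{lem:cutoff}, all the integrals below converge. An exhaustion by cut-off functions shows that $\zeta=\Phi$ and $\zeta=\varphi^2\Phi$ are admissible in \eqref{eq:weak}, after integration in $\theta$.

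We first take $\zeta=\Phi$. Proposition \ref{prop:twopoint}(2) gives
\[
J-2\av{rA(\nabla U,\nabla\log\Phi)}\ge\tfrac14\av{|\nabla U|^2}-C\av{|A|^2}.
\]
By Young's inequality and Lemma \ref{lem:weights},
\begin{equation}\label{eq:crude}
\av{|\nabla U|^2}\le8J+CGN .
\end{equation}

Next we take $\zeta=\varphi^2\Phi$. Where $u>b$ and $\varphi>0$, we have $Y<b/2$. At such points
\[
K=k,\qquad r|A|\le e^{Y-u}\le e^{-b/2},\qquad e^{4Y-4u}\le e^{-b}e^{-2Y}.
\]
Thus Proposition \ref{prop:twopoint}(1) applies, and we obtain
\begin{multline*}
\tfrac14\av{\varphi^2\mathbf 1_{\{u>b\}}}+\tfrac14\av{\varphi^2|\nabla U|^2}\le J+\av{(1-\varphi^2)\nabla U\cdot X}-2\av{\varphi\,\acal\nabla U\cdot\nabla\varphi}\\
-2\av{\varphi^2rA(\nabla U,\nabla\log\Phi)}+e^{-b}\av{e^{-2Y}|\nabla Y|^2}.
\end{multline*}
By Young's inequality and Lemmas \ref{lem:weights} and \ref{lem:cutoff}, the last three terms add up to at most $\frac14\av{\varphi^2|\nabla U|^2}+CGN/b$. Where $\varphi<1$ we have $Y>b/4$, and therefore
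\begin{equation}\label{eq:necks}
\omega^2\lesssim e^{-b/2}|A|^2 .
\end{equation}
By Lemma \ref{lem:weights}(1), $|X|^2\lesssim\omega^2(1+\xi)^4\lesssim e^{-b/2}(1+\xi)^4|A|^2$ on this set. Using \eqref{eq:crude}, we find
\[
\av{(1-\varphi^2)\nabla U\cdot X}\le e^{-b/4}\Big(\av{|\nabla U|^2}+CGN\Big)\le e^{-b/4}(8J+CGN).
\]
Altogether,
\begin{equation}\label{eq:fine}
\tfrac14\av{\varphi^2\mathbf 1_{\{u>b\}}}\le(1+8e^{-b/4})J+CGN/b .
\end{equation}

To prove (1), take $x_0=0$. Then $X=0$, so $J=0$, and \eqref{eq:fine} bounds the Gaussian area of $\{u>b,\ \varphi=1\}$ by $CG/b$. By \eqref{eq:necks}, the Gaussian area of $\{\varphi<1\}$ is at most $Ce^{-b/2}G$.

To prove (2), observe that \eqref{eq:fine} implies $J\ge-CGN/b$. On the other hand, $U$ and $|\nabla U|$ belong to $L^2(\gamma)$, so we may multiply \eqref{eq:huisken} by $U\ge0$ and integrate by parts. This yields $J\le\int U\Phi_N-\int U\Phi_0$.
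\end{proof}

\section{The entropy}\label{sec:entropy}

\begin{proposition}\label{prop:entropy}
We have $\lambda\lesssim(g+2)/\log(g+2)$. In particular, $G\lesssim g+1$.
\end{proposition}

\begin{proof}
Let $b\ge1$, and consider the map $(x,t)\mapsto x+t\nu(x)$ on the set where $u(x)\le b$ and $|t|<(2\Lambda e^b\omega(x))^{-1}$. Here $|t|<1/(2K(x))$, so $x$ is the unique point of $\Sigma$ nearest to $x+t\nu(x)$. The map is therefore injective, and its Jacobian is at least $\frac14$. Since $|t|\,\omega\le1$, the values of $\omega\gamma$ at $x$ and at $x+t\nu(x)$ are comparable. Hence
\[
\int_{\{u\le b\}}\gamma\lesssim e^b\int_{\R^3}\omega\gamma\lesssim e^b .
\]
Adding Proposition \ref{prop:thin}(1), we get
\[
\lambda\le Ce^b+C\,\frac{g+\lambda}b\qquad\text{for all }b\ge1 .
\]
If $\lambda$ exceeds a large absolute constant, we choose $b=\frac12\log\lambda$ and absorb the terms containing $\lambda$ on the left. This leaves $\lambda\lesssim g/\log\lambda$. The proposition follows by considering the cases $\lambda\ge\sqrt{g+2}$ and $\lambda<\sqrt{g+2}$.
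\end{proof}

\section{The iteration argument}\label{sec:iteration}

We need two consequences of the Michael--Simon inequality. The first is a Poincar\'e inequality for functions with small support, in the spirit of \cite{ecker}.

\begin{lemma}\label{lem:poincare}
There is $\eps_0>0$ such that $\int f^2\gamma\lesssim\int|\nabla f|^2\gamma$ for every locally Lipschitz function $f\ge0$ on $\Sigma$ with $\int_{\{f>0\}}\gamma\le\eps_0$.
\end{lemma}

\begin{proof}
After truncating $f$ and multiplying it by cut-off functions, we may assume that it has compact support. Multiplying $\lin|x|^2=4-|x|^2$ by $f^2\gamma$ and integrating by parts gives $\int f^2|x|^2\gamma\le8\int f^2\gamma+16\int|\nabla f|^2\gamma$. Thus
\[
\int_{\{|x|\ge8\}}f^2\gamma\le\tfrac18\int f^2\gamma+\tfrac14\int|\nabla f|^2\gamma .
\]
Now apply \eqref{eq:MS} to $\eta f$, where $\eta=1$ on $B_8$ and $\eta=0$ outside $B_9$. The Cauchy--Schwarz inequality gives $\int_{B_8}f^2\gamma\le C\eps_0\int(f^2+|\nabla f|^2)\gamma$. We add the two estimates and take $\eps_0$ small.
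\end{proof}

\begin{lemma}\label{lem:iteration}
There is $\eps_1>0$ with the following property. Let $S$ be a properly embedded surface in the unit ball $B_1$ of $\R^3$ or $\R^4$, with mean curvature at most $2$ in norm. Let $f$ be a locally Lipschitz function on $S$ such that $\int_S|\nabla f|^2\le E$ and $\area\{f>b_0\}\le\eps_1$. Then, for every integer $n\ge1$,
\[
\area\Big(\Big\{f>b_0+\frac n{10}+C\sqrt{nE}\Big\}\cap B_{1/2}\Big)\le16^{-n}\eps_1 .
\]
\end{lemma}

\begin{proof}
Let $R_j=\frac12+2^{-j-1}$. We choose levels $b_{j+1}=b_j+\delta_j$ inductively so that the area $\alpha_j$ of $\{f>b_j\}\cap B_{R_j}$ is at most $16^{-j}\eps_1$. For $\delta>0$, let $E_j(\delta)$ be the integral of $|\nabla f|^2$ over $\{b_j<f<b_j+\delta\}$. This is a bounded continuous function of $\delta$. Let $\eta_j$ be a cut-off function between $B_{R_{j+1}}$ and $B_{R_j}$. Applying \eqref{eq:MS} to $\eta_j\min\{(f-b_j)_+/\delta_j,1\}$, we get
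\[
\sqrt{\alpha_{j+1}}\le C_1\Big(\frac{\sqrt{E_j(\delta_j)}}{\delta_j}+2^j\sqrt{\alpha_j}\Big)\sqrt{\alpha_j}.
\]
Let $\delta_j$ be the smallest $\delta\ge\frac1{10}$ for which $\delta\ge8C_1\sqrt{E_j(\delta)}$, and let $\eps_1=(8C_1)^{-2}$. Then $\alpha_{j+1}\le\alpha_j/16$, which completes the induction. By minimality, $\delta_j\le\frac1{10}+8C_1\sqrt{E_j(\delta_j)}$. The layers are disjoint, so $\sum_jE_j(\delta_j)\le E$, and $b_n\le b_0+\frac n{10}+8C_1\sqrt{nE}$.
\end{proof}

We can now assemble the pieces.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Property (3) is Proposition \ref{prop:entropy}. Property (2) follows from (1) and Young's inequality, after increasing $C$. To prove (1), fix $x_0\in\Sigma$ and use the weights of Section \ref{sec:weights}. Let
\[
b=C_2G+\sqrt{GN},\qquad U=(u-b)_+ .
\]
By Proposition \ref{prop:thin}(1), we can choose the absolute constant $C_2\ge1$ so that $\{U>0\}$ has Gaussian area at most $\eps_0$. Lemma \ref{lem:poincare} and Corollary \ref{cor:energy} then give $\int U^2\gamma\lesssim G$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:weights}(3), $\int U\Phi_N\lesssim\sqrt{G\lambda}\le G$. Proposition \ref{prop:thin}(2) now yields
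\[
\int U\Phi_0\lesssim G+\frac{GN}b\lesssim b .
\]
On $B_{\sqrt\sigma}(x_0)$ we have $\Phi_0\ge c/\sigma$. Chebyshev's inequality provides an absolute constant $C_3$ such that
\[
\area\big(\{u>C_3b\}\cap B_{\sqrt\sigma}(x_0)\big)\le\eps_1\sigma .
\]

Rescale $B_{\sqrt\sigma}(x_0)$ to the unit ball. The rescaled surface has $|H|\le1$. By Corollary \ref{cor:energy}, Lemma \ref{lem:iteration} applies to $f=u$ with $b_0=C_3b$ and $E=CG$.

Let $M=u(x_0)$, so that $r(x_0)$ is comparable to $\sqrt\sigma\,e^{-M}$. By Lemma \ref{lem:balls}(2), we have $u\ge M-C$ on a subset of the rescaled surface that lies in $B_{1/2}$ and has area at least $ce^{-2M}$. Since $16>e^2$, there is a positive integer $n\le M+C$ with $16^{-n}\eps_1<ce^{-2M}$. For this $n$, Lemma \ref{lem:iteration} forces
\[
M-C\le C_3b+\frac{M+C}{10}+C\sqrt{(M+C)G}.
\]
Hence $M\lesssim b\lesssim G+\sqrt{GN}$. Finally, $k(x_0)\le\Lambda\omega(x_0)e^M$, $N\lesssim\log(2+|x_0|)$, and $G\lesssim g+1$ by Proposition \ref{prop:entropy}.
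\end{proof}

\section{Minimal surfaces in the three-sphere}\label{sec:sphere}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Let $\nu$ be the unit normal of $\Sigma$ in $S^3$, and define $k$ by \eqref{eq:k}, with the inner product of $\R^4$. We repeat the argument with
\[
\omega=\gamma=\Phi=1,\qquad \lin=\Delta,\qquad\pcal f=\dv(\acal\nabla f),\qquad\lambda=\area(\Sigma),\qquad G=g+\lambda .
\]
The bracket $\av\cdot$ is now the integral over $\Sigma$, and $N=1$, $X=0$, $J=0$. The Gauss--Bonnet formula gives $\int|A|^2=2\lambda+8\pi(g-1)\lesssim G$, which replaces \eqref{eq:GB} and Lemma \ref{lem:weights}. As a surface in $\R^4$, $\Sigma$ has mean curvature of norm $2$, so \eqref{eq:MS} is available. We list the other changes.

In Lemma \ref{lem:balls} we work in $\R^4$. Since $|(y-x)\cdot x|=\frac12|y-x|^2$ on $S^3$, the dilated surfaces again collapse into a two-plane, and the proof is the same.

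In Proposition \ref{prop:twopoint}, equation \eqref{eq:first} and the mixed derivatives of $Z$ are unchanged. The right side of \eqref{eq:Zxx} acquires the term $-rh(1-t_i)$. Since $H=0$ and $(d-r\nu)\cdot y=0$, equation \eqref{eq:Zyy} becomes $\sum_iZ_{y_iy_i}=2$. So \eqref{eq:r} holds without the drift term, and with $\frac12r$ replaced by $r\sum_i(1+2t_i)(1-t_i)\ge r$. We now have $|d^T|^2=2rh-h^2-r^2h^2$, which gives $r/h\le\frac35+2|\nabla r|^2$. This is enough for the rest of the proof.

In Lemma \ref{lem:Y} we use Simons' identity $\Delta|A|^2=2|\nabla A|^2+4|A|^2-2|A|^4$ and $\nabla H=0$. Corollary \ref{cor:energy}, Lemma \ref{lem:cutoff} and Proposition \ref{prop:thin}(1) then give
\[
\int|\nabla u|^2\lesssim G,\qquad\area\{u>b\}\lesssim G/b\quad\text{for }b\ge1 .
\]

The normal exponential map of $\Sigma$ in $S^3$ is injective for $|t|<1/(2K)$, with Jacobian bounded below. Hence $\area\{u\le b\}\lesssim e^b$, and the area bound follows as in Proposition \ref{prop:entropy}. Finally, $\area\{u>CG\}\le\eps_1$ for a large absolute constant $C$. We apply Lemma \ref{lem:iteration} in the unit ball of $\R^4$ around any $x_0\in\Sigma$ and conclude, as in the proof of Theorem \ref{thm:main}, that $u(x_0)\lesssim G\lesssim g+1$.
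\end{proof}

\end{document}
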